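# Convergence of the immersed boundary method for a moving elastic interface in a two-dimensional Navier–Stokes fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Peskin's immersed boundary method converges for the fully coupled problem of a closed elastic string in a two-dimensional Navier–Stokes or Stokes fluid. The scheme is fully discrete, the elastic force is explicit and may be nonlinear, and the width of the discrete delta function is proportional to the mesh width $h$. On any time interval on which the exact solution is smooth, and for time steps $\tau\le c_0h$, the marker positions converge in $\ell^2$ at order $h$. The proof combines a relative energy inequality with the small-scale decomposition that Mori, Rodenberg and Spirn used for the continuous problem.

## 1. Introduction

### 1.1 The problem and the scheme

Let $\mathbb T=(\mathbb R/2\pi\mathbb Z)^2$ and $\mathbb S=\mathbb R/2\pi\mathbb Z$. A closed string $Y(\theta,t)$, $\theta\in\mathbb S$, in a fluid of density $\rho\ge0$ and unit viscosity obeys
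$$
\begin{gathered}
\rho(v_t+v\cdot\nabla v)-\Delta v+\nabla p=\int_{\mathbb S}F\,\delta(x-Y)\,d\theta,\qquad \operatorname{div}v=0,\\
Y_t=v(Y,t),\qquad F=\partial_\theta\,\sigma(Y_\theta).
\end{gathered}\tag{1}
$$
Here $\sigma=\nabla W$, where $W$ is the elastic energy density.

The immersed boundary (IB) method [13, 14] uses a periodic grid of width $h$, markers $X_j$ with labels $\theta_j=j\kappa\in\mathbb S$, and times $t_n=n\tau$. Write $D$ for the centered difference gradient, $\nabla_h$ for the forward one, $\Delta_h$ for the five-point Laplacian, and $d_tf^n=(f^{n+1}-f^n)/\tau$. Let $\delta_h(x)=h^{-2}\beta(x_1/h)\beta(x_2/h)$, extended periodically. The scheme is
$$
\begin{gathered}
F_j^n=\frac1\kappa\Big[\sigma\Big(\frac{X^n_{j+1}-X^n_j}\kappa\Big)-\sigma\Big(\frac{X^n_j-X^n_{j-1}}\kappa\Big)\Big],\\
\rho\,(d_tu^n+u^n\cdot Du^n)-\Delta_hu^{n+1}+Dp_h^{n+1}=\sum_jF^n_j\,\delta_h(x-X^n_j)\,\kappa,\qquad D\cdot u^{n+1}=0,\\
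d_tX^n_j=\sum_xu^{n+1}(x)\,\delta_h(x-X^n_j)\,h^2 .
\end{gathered}\tag{2}
$$
If $\rho=0$, we require $v$ and $u^{n+1}$ to have mean zero. Each step determines $u^{n+1}$ and $X^{n+1}$ uniquely.

### 1.2 Previous results

The method dates from 1972. The best convergence results I know are the following.

- Mori [11] proved convergence of the velocity for stationary Stokes flow with a prescribed force on a fixed curve, and for a simple small-amplitude dynamic problem. Liu and Mori [8] and Saito and Sugitani [15] proved further stationary estimates.
- Tong [16] treated a moving string in Stokes flow with a mollified delta function, but without grids or time steps. He either assumes uniform higher-order and chord–arc bounds on the approximate strings, or modifies the model by a Fourier filter.
- Milewski and Peskin [9] proved convergence for one elastically bound particle in a Navier–Stokes fluid, with a delta function whose width stays fixed as $h\to0$. About immersed boundaries they write that "numerical convergence to the fully coupled equations is still unproved."
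- Fernández, Li and Olshanskii [2] proved convergence with a deforming interface for a different method, a semidiscrete cut finite element method of degree at least three. They need the high order to obtain Lipschitz bounds from inverse inequalities.

For well-posedness of (1) in the plane, see [7, 12] for $\rho=0$ and [17] for $\rho>0$.

### 1.3 The new result

We make three assumptions.

**(A1)** The function $\beta$ is Lipschitz and compactly supported. For all $y\in\mathbb R$,
$$\sum_{j\in\mathbb Z}\beta(j-y)=1,\qquad \sum_{j\in\mathbb Z}(j-y)\beta(j-y)=0 .$$

**(A2)** The triple $(v,p,Y)$ solves (1) on $[0,T]$. The map $Y:\mathbb S\times[0,T]\to\mathbb R^2$ is smooth, and each $Y(\cdot,t)$ embeds $\mathbb S$ in $\mathbb T$, with image $\Gamma(t)$. The velocity is continuous, and $v,p$ are smooth in $(x,t)$ up to the moving curve from either side.

**(A3)** The maps $W:\mathbb R^2\to\mathbb R$ and $\sigma:\mathbb R^2\to\mathbb R^2$ satisfy $|\sigma(\mathsf p)|\le C(1+|\mathsf p|)$ and
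$$W(\mathsf p|\mathsf q):=W(\mathsf p)-W(\mathsf q)-\sigma(\mathsf q)\cdot(\mathsf p-\mathsf q)\le C|\mathsf p-\mathsf q|^2\qquad(\mathsf p,\mathsf q\in\mathbb R^2).$$
Near the range of $Y_\theta$, $W$ is smooth and $\sigma=\nabla W$. For $\mathsf q$ in that range and all $\mathsf p$, we have $W(\mathsf p|\mathsf q)\ge c|\mathsf p-\mathsf q|^2$ with $c>0$.

Peskin's four-point function and the centered B-splines of positive degree satisfy (A1). Smoothness of the exact solution is also assumed in [2, 9].

Assumption (A3) holds for the usual spring law $W=\frac k2(|\mathsf p|-\ell)^2$, with $\sigma(0)=0$, whenever $k>0$ and $0\le\ell<\min|Y_\theta|$. Indeed,
$$\tfrac k2(1-\ell/|\mathsf q|)\,|\mathsf p-\mathsf q|^2\le W(\mathsf p|\mathsf q)\le\tfrac k2|\mathsf p-\mathsf q|^2 .$$

We identify $X^n$ with its piecewise linear interpolant. The symbol $\|\cdot\|$ denotes the $L^2$ norm on $\mathbb S$, on $\mathbb T$, or on the grid with weight $h^2$.

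**Theorem.** *Assume (A1)–(A3), and fix $C_0>0$ and $0<\varepsilon\le1/20$. There are $h_0,c_0,C>0$ with the following property. Let*
$$h\le h_0,\qquad\kappa\le C_0h,\qquad\tau\le c_0h,\qquad X^0_j=Y(\theta_j,0).$$
*If $\rho>0$, let also $D\cdot u^0=0$ and $\|u^0-v(0)\|\le C_0h$. Then the solution of (2) satisfies*
$$\max_{t_n\le T}\|X^n-Y(t_n)\|\le Ch,\qquad \max_{t_n\le T}\|X^n-Y(t_n)\|_\infty\le Ch^{3/4},$$
$$\Big(\sum_{0<t_n\le T}\tau\|u^n-v(t_n)\|^2\Big)^{1/2}\le Ch^{1-2\varepsilon},$$
$$\max_{t_n\le T}\Big(\|\partial_\theta(X^n-Y(t_n))\|^2+\rho\|u^n-v(t_n)\|^2\Big)+\sum_{0<t_n\le T}\tau\|\nabla_h(u^n-v(t_n))\|^2\le Ch .$$

No smallness of the data or of $T$ is required, and nothing is assumed about the computed solution. The markers may be arbitrarily dense. First order is the rate observed in computations [6]. To my knowledge this is the first convergence theorem for the IB method applied to the nonlinear moving-interface problem. The three-dimensional problem is not treated here.

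### 1.4 Idea of the proof

The error $e=X-Y$ is as large as the width of $\delta_h$, so we do not linearize the scheme. We combine two estimates instead.

The first is a relative energy inequality in the spirit of Dafermos [1]. It bounds the *square* $\|e_\theta\|^2$ in terms of the *first power* of $\|e\|$. It requires moving the kink of $v$ away from the computed curve. This step is related to the adapted comparison velocity of Fischer and Hensel [3].

The second uses the key idea of Mori, Rodenberg and Spirn [12], the small-scale decomposition, which goes back to [5]. On the curve, the differentiated Stokeslet is a Hilbert transform plus a smoother remainder, so the string obeys a parabolic equation of order one. We apply this to test functions, as in an Aubin–Nitsche duality argument. The low frequencies of $e$, corrected for inertia, then obey such an equation, with sources that are *quadratic* in the energy error.

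Together the two estimates close for $\|e\|+\|e_\theta\|^2$.

## 2. Preliminaries

We assume $\rho>0$ until §7.3. The inner product is written $\langle\cdot,\cdot\rangle$ on $\mathbb S$, and $(\cdot,\cdot)$ on $\mathbb T$ or the grid. The norm $\|\cdot\|_\alpha$ is that of $H^\alpha$, with Fourier weight $(1+|k|^2)^{\alpha/2}$. For grid functions, $\|\varphi\|_1=\|\varphi\|+\|\nabla_h\varphi\|$.

Let $V_h=\{\varphi:D\cdot\varphi=0\}$, and let $I$ denote piecewise linear interpolation at the $\theta_j$. Set $Y^n=Y(t_n)$, and similarly $v^n$ and $F^n$.

### 2.1 Transfer operators

Let $\mathcal B$ be bilinear interpolation. Let $\mu_i$ be averaging over $[-h,h]$ in the $i$-th direction, so that $\mu_i\partial_i=D_i$. Define
$$J\varphi(y)=\sum_x\varphi(x)\delta_h(x-y)h^2,\quad R\varphi=(\mu_1\mathcal B\varphi_1,\mu_2\mathcal B\varphi_2),\quad \Pi^*\varphi=(\mu_2\mathcal B\varphi_1,\mu_1\mathcal B\varphi_2).$$
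Let $\Pi$ be the adjoint of $\Pi^*$. It takes averages around grid points with even kernels of mass one and radius at most $3h$. It is bounded from $L^2$, $H^1$ and $W^{1,\infty}$ to their grid analogues.

Since $\mu_i\partial_i=D_i$, the operator $R$ maps $V_h$ to divergence-free fields, and $\Pi$ maps divergence-free fields to $V_h$. (Compare the composite splines of [4].) By (A1), $J\Pi$ reproduces affine functions locally.

Each $\mathcal T\in\{J,R,\Pi^*\}$ is local and reproduces constants. So if $x_y$ is a grid point nearest to $y$,
$$|\nabla\mathcal T\varphi(y)|+h^{-1}|\mathcal T\varphi(y)-\varphi(x_y)|\lesssim\sum_{|x-y|\le Ch}|\nabla_h\varphi(x)|.\tag3$$

**Lemma 1.** *For $\varphi\in V_h$ there are divergence-free fields $\varphi^\flat,\varphi^\sharp$, linear in $\varphi$ and with equal means, such that for all divergence-free $\zeta\in H^1$,*
$$(\varphi,\Pi\zeta)=(\varphi^\flat,\zeta),\qquad(\nabla_h\varphi,\nabla_h\Pi\zeta)=(\varphi^\flat,-\Delta_h\zeta)=(\nabla\varphi^\sharp,\nabla\zeta).$$
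*Moreover $\|\varphi^\flat\|\lesssim\|\varphi\|$, and*
$$\|\nabla\varphi^\flat\|+h^{-1}\|\varphi^\flat-J\varphi\|+h^{-1/2}\|(\varphi^\sharp-J\varphi)\circ Y\|\lesssim\|\nabla_h\varphi\| .$$

*Proof.* Put $\varphi^\flat=\mathbb P\Pi^*\varphi$, where $\mathbb P$ is the Leray projection. Obtain $\varphi^\sharp$ from $\varphi^\flat$ by the Fourier multiplier
$$m(k)=\frac{4\sum_i\sin^2(k_ih/2)}{h^2|k|^2},\qquad m(0)=1.$$
The identities hold because $\Pi^*$ commutes with $\Delta_h$.

We have $\varphi^\flat-R\varphi=\mathbb P(\Pi^*\varphi-R\varphi)$, $0\le m\le1$, and $1-m\lesssim h|k|$. By (3), both $f=\varphi^\flat-J\varphi$ and $f=\varphi^\sharp-J\varphi$ therefore satisfy $\|f\|+h\|\nabla f\|\lesssim h\|\nabla_h\varphi\|$. The trace inequality $\|f\circ Y\|^2\lesssim\|f\|\|f\|_1$ gives the last bound. ∎

### 2.2 The induction

Put
$$e^n=X^n-Y^n,\qquad v_h^n=\Pi v^n,\qquad w^n=u^n-v_h^n\in V_h,\qquad\omega^n=(w^n)^\flat .$$
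For $K,\lambda\ge2$ to be chosen, let
$$E_n=Kh\exp(\lambda t_n),\qquad\gamma=K^{-1}+\lambda^{-1}.$$
Then $h+\sum_{n<m}\tau E_n\le\gamma E_m$. We shall prove by induction that
$$\|e^n\|\le E_n,\qquad\|e^n_\theta\|^2+\|w^n\|^2\le E_n.\tag{H$_n$}$$
Initially $\|e^0\|_1+\|w^0\|\lesssim h$ and $\|w^0\|_1\lesssim1$, so (H$_0$) holds for large $K$.

**Constants.** The constants $c,C$ and those implicit in $\lesssim$ and $O(\cdot)$ are independent of $K,\lambda,h,\kappa,\tau$ and the time index. We choose $K$ and $\lambda$ first, and then $c_0\le1$ and $h_0$.

Set $L=h^{-1/2-\varepsilon}$ and $s=4\varepsilon\le1/5$. Since $h\le E_n\le K\exp(\lambda T)h$, comparing powers of $h$ shows that for small $h_0$,
$$E_n^{7/4}L^{4/3}\le h,\qquad E_n^{5/4}L^{1/6}\le h,\qquad E_n^{1/2}L^{1-3\varepsilon}\le1,\qquad E_n\le h^{1-s}.\tag4$$
The first inequality implies $E_n^{3/4}L^{4/3}\le1$. Also $\tau L\to0$ as $h\to0$.

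**From now on we fix $m\ge1$ with $t_m\le T$ and assume (H$_n$) for all $n<m$.** A quantity without a time index is taken at such a level $n$. In particular $E=E_n$, and $\|e\|_\infty\lesssim E^{3/4}$ by interpolation.

Let $S=\sigma(X_\theta)-\sigma(Y_\theta)$ and $A=\nabla^2W(Y_\theta)$. By (A3), $A$ is smooth, symmetric and uniformly positive definite. Taylor's formula for small $|e_\theta|$ and the growth bound for large $|e_\theta|$ give
$$|S|\lesssim|e_\theta|,\qquad|S-Ae_\theta|\lesssim|e_\theta|^2.\tag5$$

## 3. The error equation

Since $\sigma(X_\theta)$ is piecewise constant, summation by parts gives the exact identity
$$\sum_jF_j^n\cdot J\varphi(X_j^n)\,\kappa=-\langle\sigma(X_\theta),\partial_\theta(J\varphi\circ X)\rangle .$$
Hence, for $\varphi\in V_h$,
$$\rho(d_tw^n,\varphi)+(\nabla_hw^{n+1},\nabla_h\varphi)+\rho B(\varphi)=\mathcal F(J\varphi)-\mathcal R(\varphi),\tag6$$
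where
$$
\begin{aligned}
\mathcal F(U)&=-\langle S,\partial_\theta(U\circ X)\rangle+\langle F,U\circ X-U\circ Y\rangle,\\
B(\varphi)&=(v_h\cdot Dw+w\cdot Dv_h+w\cdot Dw,\varphi),\\
\mathcal R(\varphi)&=\rho(d_tv_h^n+v_h\cdot Dv_h,\varphi)+(\nabla_hv_h^{n+1},\nabla_h\varphi)-\langle F,J\varphi\circ Y\rangle .
\end{aligned}
$$

**Lemma 2.** *For $\varphi\in V_h$ and divergence-free Lipschitz $\zeta\in H^{1+s}$,*
$$|\mathcal R(\varphi)|\lesssim h^{1/2}\|\varphi\|_1,\qquad|\mathcal R(\Pi\zeta)|\lesssim h\|\zeta\|_{W^{1,\infty}},$$
$$|B(\varphi)|\lesssim\|w\|(1+\|w\|_1)\|\nabla_h\varphi\|,\qquad|B(\Pi\zeta)|\lesssim(\|\omega\|_{-s}+h\|w\|_1)\|\zeta\|_{1+s}+E\|\nabla\zeta\|_\infty .$$

*Proof.* Subtract from $\mathcal R(\varphi)$ the weak form of (1) at time $t_n$, tested with $R\varphi$. Let $\Sigma$ be the set of grid points within $Ch$ of $\Gamma(t_n)$.

In the volume terms, the coefficient of each $h^2\varphi(x)$ or $h^2\nabla_h\varphi(x)$ is a difference of two local approximations of the same quantity, namely $v_t$, $v\cdot\nabla v$ or $\nabla v$. This difference is $O(h)$ off $\Sigma$, where $v$ is smooth. It is $O(1)$ on $\Sigma$, because $v$ is Lipschitz in $(x,t)$. By (3), the remaining term $\langle F,(R\varphi-J\varphi)\circ Y\rangle$ is $O(h^2\sum_\Sigma|\nabla_h\varphi|)$. Thus
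$$|\mathcal R(\varphi)|\lesssim\sum_xh^2(h+1_\Sigma)(|\varphi|+|\nabla_h\varphi|).$$
Since $\Sigma$ has $O(1/h)$ points, both bounds on $\mathcal R$ follow.

Let $D_i^\pm$ be the one-sided differences. For $a\in V_h$, summation by parts gives
$$(a\cdot Db,\varphi)=-\tfrac12\sum_{i,\pm}\big(a_i(\cdot\pm h\mathbf e_i)\,b,\,D_i^\pm\varphi\big).$$
The first bound on $B$ follows from this and Ladyzhenskaya's inequality $\|w\|_{L^4}^2\lesssim\|w\|\|w\|_1$, applied to $\mathcal Bw$.

For $\varphi=\Pi\zeta$, the quadratic part of $B$ is $O(\|w\|^2\|\nabla\zeta\|_\infty)$. In the linear part, $D_i^\pm\Pi\zeta$ is a local average of $\partial_i\zeta$, and the adjoint of this averaging reproduces constants. By (3) and Lemma 1, the linear part equals
$$-(v\otimes\omega+\omega\otimes v,\nabla\zeta)+O(h\|w\|_1\|\nabla\zeta\|).$$
Multiplication by the Lipschitz function $v$ is bounded on $H^s$, which gives the last bound. ∎

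The polygon $X$ is not known to be embedded. The next lemma replaces the trace estimates that an embedding would provide.

**Lemma 3.** *For every grid function $\varphi$ and every $\psi\in L^4(\mathbb S)$,*
$$\|\partial_\theta(J\varphi\circ X)\|\lesssim E^{1/2}h^{-1}\|\nabla_h\varphi\|,\tag7$$
$$|\langle\psi,J\varphi\circ X-J\varphi\circ Y\rangle|\lesssim E^{1/2}\|\psi\|_{L^4}\|\nabla_h\varphi\|.\tag8$$

*Proof.* Distances are taken on $\mathbb T$ and $\mathbb S$. By (A2), $|Y(\theta)-Y(\theta')|\ge2c|\theta-\theta'|$. Let $\mathcal M$ be the uncentered maximal operator, and let $\mathcal G=\{\mathcal Me_\theta\le c\}$. Then $|\mathbb S\setminus\mathcal G|\lesssim E$, and
$$|X(\theta)-X(\theta')|\ge c|\theta-\theta'|\qquad\text{for }\theta\in\mathcal G.$$
So the preimage under $X$ of a ball of radius $Ch$ has measure $O(E)$. The integral of $|X_\theta|^2\lesssim1+|e_\theta|^2$ over this preimage is also $O(E)$. With (3), this proves (7).

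Let $U=J\varphi$. The embedding $H^1\subset L^{16}$ and an inverse inequality give $\operatorname{osc}U\lesssim h^{-1/8}\|\nabla_h\varphi\|$. So $\mathbb S\setminus\mathcal G$ contributes $O(E^{3/4}h^{-1/8}\|\psi\|_{L^4}\|\nabla_h\varphi\|)$ to (8). This is acceptable by (4).

On $\mathcal G$ we use the standard potential estimate
$$|U(y_1)-U(y_2)|\lesssim\sum_{i=1,2}\int_{|x-y_i|\le|y_1-y_2|}\frac{|\nabla U(x)|}{|x-y_i|}\,dx .$$
It bounds the contribution of $\mathcal G$ by $C\|\nabla U\|(\|k_X\|+\|k_Y\|)$, where
$$k_Z(x)=\int_{\mathcal G}|\psi(\theta)|\,\frac{1_{\{|x-Z(\theta)|\le|e(\theta)|\}}}{|x-Z(\theta)|}\,d\theta .$$
Expand $\|k_Z\|^2$, and by symmetry restrict to $|e(\theta')|\le|e(\theta)|$. The integral in $x$ is at most $C\log^+\big(4|e(\theta)|/|Z(\theta)-Z(\theta')|\big)$. Hence, for $Z=X$ and $Z=Y$,
$$\|k_Z\|^2\lesssim\iint|\psi(\theta)||\psi(\theta')|\log^+\frac{C|e(\theta)|}{|\theta-\theta'|}\,d\theta'd\theta\lesssim\int|e|\,|\psi|\,\mathcal M\psi\,d\theta\lesssim E\|\psi\|_{L^4}^2 .\qquad∎$$

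## 4. Test fields adapted to the computed curve

If a field $z$ has a kink on $\Gamma$, the gradient of $J\Pi z-z$ can be of order one near $\Gamma$. We remove the kink in a thin layer that contains the polygon $X$.

Let $\mathbf t=Y_\theta/|Y_\theta|$. Choose the unit normal $\nu$ with $\nu^\perp=\mathbf t$, where $(y_1,y_2)^\perp=(-y_2,y_1)$. Near $\Gamma$ use the coordinates $x=Y(\theta)+r\nu(\theta)$.

Let $\chi_E(\theta)=E^{-1}\chi(\theta/E)$ be a smooth nonnegative mollifier supported in $[-E,E]$. Define the layer width
$$\eta=C_*E+2\,\chi_E*|e| ,$$
where $C_*$ is fixed below. By (H$_n$),
$$\|\eta\|\lesssim E,\qquad\|\eta\|_\infty\lesssim E^{3/4},\qquad\|\eta'\|_\infty\lesssim1,\qquad\|\eta''\|\lesssim E^{-1/2}.\tag9$$

Let $C_1h$ be twice the radius of the stencil of $J\Pi$. We claim that for large $C_*$,
$$\text{the ball of center }Y(\theta_0)\text{ and radius }\varrho=|e(\theta_0)|+C_1h\text{ lies in }\{|r|<\eta(\theta)\}\tag{10}$$
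for every $\theta_0$. In this ball, $|r|\le\varrho$ and $|\theta-\theta_0|\lesssim\varrho$. If $|\theta'-\theta|\le E$, then
$$|e(\theta')|\ge|e(\theta_0)|-E^{1/2}(C\varrho+E)^{1/2}\ge\varrho/2-C'E.$$
So any $C_*>2C'$ works.

Fix $g\in C^{1,1}(\mathbb R)$, supported in $[0,2]$, with $g(y)=y^2/2$ on $[0,1]$. For smooth $\psi:\mathbb S\to\mathbb R^2$ define
$$a=-\frac{\psi\cdot Y_\theta}{|Y_\theta|^2},\qquad\Phi^n[\psi]=a(\theta)\,\eta(\theta)^2\,g\big(r/\eta(\theta)\big),$$
$$[\psi]=\sum_{j=0}^2L^{-j}\|\partial_\theta^j\psi\|_\infty,\qquad\|\psi\|_*=\|\psi\|_{L^4}+L^{-1/6}[\psi].$$

Call $z$ a *$\psi$-field* if it is continuous, divergence-free and $C^2$ up to $\Gamma$ from both sides, and if $\partial_rz$ jumps by $a\mathbf t$ as $r$ increases through $0$. We write $C^j_\pm$ for the piecewise $C^j$ norm.

The velocity $v^n$ is an $F^n$-field. Indeed, incompressibility makes the jump of $\partial_rv$ tangential, and (1) says that $p\nu-\partial_rv$ jumps by $F/|Y_\theta|$. A smooth divergence-free field is a $0$-field.

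**Lemma 4.**

(i) $\|\Phi[\psi]\|_2\lesssim E^{1/2}\|\psi\|_*$ *and* $\|\Phi[\psi]\|_1\lesssim E^{5/4}\|\psi\|_*$.

(ii) $\|\Phi^n[\psi]-\Phi^{n-1}[\psi]\|\lesssim\tau E_n^{1/2}\|\psi\|_*$ *for $1\le n<m$.*

(iii) *Let $z$ be a $\psi$-field. Put $U=J\Pi(z-\nabla^\perp\Phi[\psi])$ and*
$$N=\|z\|_{C^1_\pm}+[\psi]+E^{1/2}\big(\|z\|_{C^2_\pm}+[\psi']\big).$$
*Then*
$$\|\partial_\theta(U\circ X-z\circ Y)\|\lesssim E^{1/2}N,\qquad\mathcal F(U)=-\langle Ae_\theta,\partial_\theta(z\circ Y)\rangle+O(EN).$$

*Proof.* (i) The function $\eta^2g(r/\eta)$ is supported in $0\le r\le2\eta$. Its derivatives of order $j\le2$ in $(r,\eta)$ are $O(\eta^{2-j})$. By (4) and (9), $\eta|a'|+\eta^2|a''|\lesssim\|\psi\|_*$. Therefore
$$|\Phi|+|\nabla\Phi|\lesssim\eta(|\psi|+\|\psi\|_*),\qquad|\nabla^2\Phi|\lesssim|\psi|+\|\psi\|_*+|\psi|\,\eta|\eta''| .$$
Square these bounds and integrate over the layer. The result follows from $\|\eta\|_\infty\lesssim E^{3/4}$ and
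$$\int\eta\,(|\psi|^2+\|\psi\|_*^2)\,d\theta\lesssim E\|\psi\|_*^2,\qquad\int\eta^3|\eta''|^2|\psi|^2d\theta\lesssim E^{5/4}L^{1/3}\|\psi\|_*^2\le E\|\psi\|_*^2 .$$

(ii) By (2),
$$\|e^n-e^{n-1}\|_\infty\lesssim\tau(1+\|w^n\|_\infty)\lesssim\tau E^{1/2}/h.$$
Also $E_n-E_{n-1}\le\tau$ for small $h$. The derivative of $\chi_E*|e^{n-1}|$ with respect to the scale $E\in[E_{n-1},E_n]$ is $O(E^{-1/2}\|e_\theta^{n-1}\|)=O(1)$. Hence $\|\eta^n-\eta^{n-1}\|_\infty\lesssim\tau E^{1/2}/h$.

Define $\Phi(t)$ on $[t_{n-1},t_n]$ using the curve $Y(t)$ and the linear interpolant in time of $\eta$. At fixed $x$, by (4),
$$|\partial_t\Phi|\lesssim\eta^2(|\psi|+|\psi'|)+\eta|\psi|(1+|\eta_t|)\lesssim\big(1+E^{5/4}L^{1/6}h^{-1}\big)\|\psi\|_*\lesssim\|\psi\|_* .$$
The support of $\Phi(t)$ has area $O(E)$. Integrating in $t$ gives (ii).

(iii) Let $\tilde z=z-\nabla^\perp\Phi$. On $\{|r|<\eta\}$ we have $\Phi=a\,r_+^2/2$. So $\tilde z=z$ on $\Gamma$, and $\nabla\tilde z$ has no jump across $\Gamma$. Since $\eta\lesssim1/L$, on this set
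$$|\nabla\tilde z|\lesssim N,\qquad|\nabla^2\tilde z|\lesssim E^{-1/2}N .$$
By (10), these bounds hold on the stencils of all points near the segment from $Y(\theta)$ to $X(\theta)$. Because $J\Pi$ reproduces affine functions, $U-\tilde z$ has Lipschitz constant $O(hE^{-1/2}N)$ near that segment. Consequently,
$$|U\circ X-U\circ Y|\lesssim N|e|,\qquad|\partial_\theta(U\circ X-z\circ Y)|\lesssim N|e_\theta|+E^{-1/2}N(|e|+h|X_\theta|).$$
Both claims now follow from (H$_n$) and (5). ∎

## 5. The relative energy estimate

**Proposition 5.** *We have*
$$\|e^m_\theta\|^2+\|w^m\|^2+\sum_{n=0}^m\tau\|w^n\|_1^2\lesssim\gamma E_m .$$

*Proof.* Let $\mathcal E^n=\int W(X^n_\theta|Y^n_\theta)\,d\theta$, which is comparable to $\|e^n_\theta\|^2$. Write $\mathsf p,\mathsf p'$ for $X_\theta^n,X_\theta^{n+1}$ and $\mathsf q,\mathsf q'$ for $Y_\theta^n,Y_\theta^{n+1}$. Then
$$W(\mathsf p'|\mathsf q')-W(\mathsf p|\mathsf q)=S\cdot(\mathsf p'-\mathsf p)+W(\mathsf p'|\mathsf p)-W(\mathsf q'|\mathsf q)-(\sigma(\mathsf q')-\sigma(\mathsf q))\cdot(\mathsf p'-\mathsf q').$$
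Here $\mathsf q'-\mathsf q=O(\tau)$ and $\sigma(\mathsf q')-\sigma(\mathsf q)=A(\mathsf q'-\mathsf q)+O(\tau^2)$. By (A3), the right side is at most
$$\tau S\cdot\partial_\theta d_te+(S-Ae_\theta)\cdot(\mathsf q'-\mathsf q)+C\big(|\mathsf p'-\mathsf p|^2+\tau^2+\tau^2|e_\theta|\big).$$
With (5), this gives
$$d_t\mathcal E^n\le\langle S,\partial_\theta d_te\rangle+CE+C\tau\|\partial_\theta d_tX\|^2.\tag{11}$$

Let $Z=Ju^{n+1}\circ X$, so that $d_tX=IZ$. Let $\mathcal D=\|\nabla_hw^{n+1}\|$. By (7) and $\kappa\le C_0h$,
$$\|\partial_\theta IZ\|\le\|Z_\theta\|\lesssim1+E^{1/2}h^{-1}\mathcal D,\qquad\|IZ-Z\|\lesssim\kappa\|Z_\theta\|\lesssim h+E^{1/2}\mathcal D.\tag{12}$$
We have $\tau Eh^{-2}\le c_0K\exp(\lambda T)$. Choose $c_0$ so small that the last term of (11) is at most $CE+\mathcal D^2/4$.

Put $\Phi^n=\Phi^n[F^n]$, and note that $\|F^n\|_*\lesssim1$. We use the test function
$$\varphi=u^{n+1}-\Pi(v^n-\nabla^\perp\Phi^n)=w^{n+1}+\Pi(v^{n+1}-v^n)+\Pi\nabla^\perp\Phi^n\in V_h .$$
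In one step the curve sweeps an area $O(\tau)$, so $\|v^{n+1}-v^n\|_1\lesssim\tau^{1/2}$. Also $\|v^{n+1}-v^n\|\lesssim\tau$. By Lemma 4(i), $\|\varphi-w^{n+1}\|_1\lesssim E^{1/2}$.

With $U=J\Pi(v^n-\nabla^\perp\Phi^n)$, decompose
$$d_te=(IZ-Z)+(U\circ X-d_tY)+J\varphi\circ X .$$
We pair the derivative of each part with $S$.

- The function $IZ-Z$ vanishes at the nodes and $\sigma(X_\theta)$ is piecewise constant. So the first part gives $\langle F,IZ-Z\rangle$, which (12) bounds.
- We have $d_tY=v\circ Y+O(\tau)$ in $C^1$. By Lemma 4(iii), with $N\lesssim1$, the second part gives $O(E)$.
- By (8), the third part gives $-\mathcal F(J\varphi)+O(E^{1/2}\|\nabla_h\varphi\|)$.

Therefore
$$d_t\mathcal E^n\le-\mathcal F(J\varphi)+\tfrac14\mathcal D^2+C(E+E^{1/2}\mathcal D).$$
Substitute (6) for $\mathcal F(J\varphi)$ and apply Lemma 2. This yields
$$
\begin{aligned}
d_t\Big(\mathcal E^n+\frac\rho2\|w^n\|^2\Big)&+\frac{\rho\tau}2\|d_tw^n\|^2+\frac34\mathcal D^2+\rho(d_tw^n,\Pi\nabla^\perp\Phi^n)\\
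&\lesssim\tau\|d_tw^n\|+E^{1/2}(1+\|w^n\|_1)(\mathcal D+E^{1/2})+h^{1/2}\|w^{n+1}\| .
\end{aligned}
$$
Since $\|w^{n+1}\|\le E^{1/2}+\tau\|d_tw^n\|$, Young's inequality gives
$$d_t\Big(\mathcal E^n+\frac\rho2\|w^n\|^2\Big)+\frac12\|\nabla_hw^{n+1}\|^2+\rho(d_tw^n,\Pi\nabla^\perp\Phi^n)\lesssim E_n(1+\|\nabla_hw^n\|^2).$$

Multiply by $\tau$ and sum over $n<m$. For $n\ge1$, the terms $E_n\|\nabla_hw^n\|^2$ are absorbed on the left when $h$ is small. For $n=0$ we use $\|w^0\|_1\lesssim1$. Summation by parts gives
$$\sum_{n<m}\tau(d_tw^n,\Pi\nabla^\perp\Phi^n)=(\omega^m,\nabla^\perp\Phi^{m-1})-(\omega^0,\nabla^\perp\Phi^0)-\sum_{n=1}^{m-1}\big(\omega^n,\nabla^\perp(\Phi^n-\Phi^{n-1})\big).$$
In the last sum, move the derivative onto $\omega^n$. By Lemma 4(i),(ii) and $\|F^n-F^{n-1}\|_*\lesssim\tau$, the whole expression is
$$O\Big(E_m^{5/4}\|w^m\|+h+\sum_{n=1}^{m-1}\tau E_n^{1/2}\|\nabla_hw^n\|\Big).$$
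Young's inequality and $E_m^{5/2}\le h$ now give
$$\mathcal E^m+\|w^m\|^2+\sum_{n=0}^m\tau\|\nabla_hw^n\|^2\lesssim h+\sum_{n<m}\tau E_n\le\gamma E_m .$$
The same bound at earlier levels controls $\sum_{n\le m}\tau\|w^n\|^2$. ∎

## 6. Small-scale decomposition of the error

### 6.1 The single layer potential

Let $G=(-\Delta)^{-1}\mathbb P$ on mean-zero fields, with $G=0$ on constants. For smooth $\psi$ define
$$z^n[\psi]=G\int_{\mathbb S}\psi(\theta)\,\delta(\cdot-Y^n(\theta))\,d\theta .$$
Write $z=z^n[\psi]$. For divergence-free $\zeta\in H^1$,
$$(z,\zeta)=\langle\psi,(G\zeta)\circ Y\rangle,\qquad(\nabla z,\nabla\zeta)=\langle\psi,\zeta\circ Y-\operatorname{mean}\zeta\rangle.\tag{13}$$
The trace theorem and duality give $\|z\|_{1+s}\lesssim\|\psi\|$.

The kernel of $G$ is smooth away from $0$. Near $0$ it differs by a smooth function from the Stokeslet
$$\frac1{4\pi}\Big(-\log|x|\,\mathrm{Id}+\frac{x\otimes x}{|x|^2}\Big).$$
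We use a classical theorem [10]. On a smooth closed curve, a layer potential whose kernel is odd, homogeneous of degree $-1$ and smooth off $0$ maps $C^{j,\varepsilon}$ densities boundedly to functions that are $C^{j,\varepsilon}$ up to the curve from either side. Applied to $\nabla z$, together with Sobolev embedding, it gives
$$\|z\|_{C^{j+1}_\pm}\lesssim\|\psi\|_{j+1/2+\varepsilon},\qquad j=0,1.\tag{14}$$
The same jump relation as for $v$ shows that $z$ is a $\psi$-field.

Let $H$ be the Hilbert transform, with symbol $-i\operatorname{sgn}k$. The decomposition of [12] takes the form
$$\partial_\theta(z\circ Y)=-\tfrac14H\psi+\mathcal K\psi,\tag{15}$$
where $\mathcal K$ has a smooth kernel, uniformly in time.

To see this, note that $(Y(\theta)-Y(\theta'))/(\theta-\theta')$ is smooth and nonzero near the diagonal. So the kernel of $\psi\mapsto z\circ Y$ is
$$-\frac1{4\pi}\log\Big|2\sin\frac{\theta-\theta'}2\Big|\,\mathrm{Id}$$
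plus a smooth function. The logarithmic part has symbol $1/(4|k|)$ for $k\ne0$, which proves (15).

### 6.2 The linear parabolic estimate

Let $P$ be the Fourier projection onto $|k|\le2L$, and define
$$\mathcal A^nf=\tfrac14H(A^nf_\theta).$$
For $A=\mathrm{Id}$, the operator $-\mathcal A$ is the principal part $\Lambda$ of [12].

**Lemma 6.** *Suppose that $\xi^n=P\xi^n$ and $d_t\xi^n+P\mathcal A^n\xi^n=f^n$. Then for $|\alpha|\le1$,*
$$d_t\|\xi^n\|_\alpha^2+c\|\xi^n\|_{\alpha+1/2}^2\le C\|\xi^n\|_\alpha^2+2\langle f^n,\xi^n\rangle_{H^\alpha}+2\tau\|f^n\|_\alpha^2.\tag{16}$$
*If $f=0$, then for $l\ge n$ and $0\le\alpha\le1$,*
$$\|\xi^l\|\lesssim(t_l-t_n+\tau)^{-\alpha}\|\xi^n\|_{-\alpha}.\tag{17}$$

*Proof.* The operator $\mathcal A$ is pseudodifferential, with principal symbol $\frac14A|k|$. So it satisfies Gårding's inequality
$$\langle\mathcal A\xi,\xi\rangle_{H^\alpha}\ge c\|\xi\|_{\alpha+1/2}^2-C\|\xi\|_\alpha^2.$$
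Also $\tau\|P\mathcal A\xi\|_\alpha^2\lesssim\tau L\|\xi\|_{\alpha+1/2}^2$, and $\tau L$ is small. Inserting these bounds into $d_t\|\xi\|_\alpha^2=2\langle d_t\xi,\xi\rangle_{H^\alpha}+\tau\|d_t\xi\|_\alpha^2$ gives (16).

Let $f=0$. By (16), the evolution is uniformly bounded on $H^\alpha$ for $|\alpha|\le1$. For $-1\le\alpha\le0$, this boundedness, the summed form of (16), and $\tau L\le1$ give
$$(t_l-t_n+\tau)\|\xi^l\|_{\alpha+1/2}^2\lesssim\sum_{j=n}^l\tau\|\xi^j\|_{\alpha+1/2}^2\lesssim\|\xi^n\|_\alpha^2 .$$
Applying this on the two halves of the interval proves (17) for $\alpha=1$. Interpolation with $\alpha=0$ gives the other cases. ∎

### 6.3 The equation for the low frequencies

Let $Q$ be the Fourier multiplier with symbol $\chi_0(k/L)$. Here $\chi_0$ is smooth, even, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. For $\psi=P\psi$ put
$$\varphi^n[\psi]=\Pi\big(z^n[\psi]-\nabla^\perp\Phi^n[\psi]\big)\in V_h .$$
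The time index $-1$ is read as $0$. Bernstein's inequality, (14) and (4) bound the quantities in Lemma 4:
$$\|\psi\|_*\lesssim\|\psi\|_{1/3},\qquad N\lesssim(1+E^{1/2}L^{1-3\varepsilon})\|\psi\|_{1/2+s}\lesssim\|\psi\|_{1/2+s}.\tag{18}$$

For $0\le n\le m$, define the *corrected error* $\xi^n=P\xi^n$ by
$$\langle\xi^n,\psi\rangle=\langle e^n,Q\psi\rangle+\rho\,(w^n,\varphi^{n-1}[Q\psi])\qquad\text{for all }\psi .$$
We first show that $\xi^n$ is close to $Qe^n$. By Lemma 1 and (13),
$$(w^n,\varphi^l[\psi])=\langle(G\omega^n)\circ Y^l,\psi\rangle-(\omega^n,\nabla^\perp\Phi^l[\psi]).\tag{19}$$
Take $l=n-1$. By Proposition 5, Lemma 4(i) and (4), the last term is $O(E_n^{7/4}L^{4/3}\|\psi\|_{-1})=O(h\|\psi\|_{-1})$. The trace theorem then gives
$$\|\xi^n-Qe^n\|_{1/2-s}\lesssim\|\omega^n\|_{-1-s}+h,\qquad\|\xi^n-Qe^n\|_1\lesssim\|\omega^n\|_{-s}+h.\tag{20}$$

Let $\bar\omega^n$ be the Fourier truncation of $\omega^n$ to $|k|\le h^{-1/2}$. By Lemma 1, Proposition 5 and $h\le\gamma E_n$, for $n\le m$,
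$$\|\omega^n-\bar\omega^n\|\lesssim h^{1/2}\|w^n\|_1,\qquad\|\omega^n-\bar\omega^n\|_{-1}\lesssim h^{1/2}\|w^n\|\lesssim\gamma E_n.\tag{21}$$
Set
$$b_n=\|\bar\omega^n\|_{-s}+\|\bar\omega^{n+1}\|_{-s},\qquad q_n=\|w^n\|_1+\|w^{n+1}\|_1 .$$

**Proposition 7.** *For $n<m$,*
$$d_t\xi^n+P\mathcal A^n\xi^n=f_0^n+f_1^n+f_2^n,$$
*where $f_i^n=Pf_i^n$ and*
$$\|f_0^n\|\lesssim b_n,\qquad\|f_1^n\|_{-1/3}\lesssim E_n^{1/2}q_n,\qquad\|f_2^n\|_{-1/2-s}\lesssim E_n .$$

*Proof.* Let $\psi=P\psi$, and write $z=z^n[\psi]$, $\Phi=\Phi^n[\psi]$ and $\varphi^l=\varphi^l[\psi]$. We use $\simeq$ for equality up to
$$O\big(b_n\|\psi\|+E^{1/2}q_n\|\psi\|_{1/3}+E\|\psi\|_{1/2+s}\big).\tag{22}$$
By (21), $\|\omega^n\|_{-s}\|\psi\|\simeq0$. We evaluate the three terms on the right of
$$d_t\big[\langle e^n,\psi\rangle+\rho(w^n,\varphi^{n-1})\big]=\langle d_te^n,\psi\rangle+\rho(d_tw^n,\varphi^n)+\frac\rho\tau(w^n,\varphi^n-\varphi^{n-1}).\tag{23}$$

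*First term.* We have
$$d_te=(IZ-Z)+(Jv_h^{n+1}\circ X-d_tY)+Jw^{n+1}\circ X .$$
The middle expression is $O(|e|+h)$ pointwise, because $v$ is Lipschitz. By (12) and (8),
$$\langle d_te,\psi\rangle\simeq\langle Jw^{n+1}\circ Y,\psi\rangle.\tag{24}$$

*Second term.* We use (6) with $\varphi=\varphi^n$. Lemma 2, applied separately to $\Pi z$ and $\Pi\nabla^\perp\Phi$, gives $B(\varphi^n)\simeq0$ and $\mathcal R(\varphi^n)\simeq0$. Lemma 4(i), Lemma 1 and (13) give
$$(\nabla_hw^{n+1},\nabla_h\varphi^n)\simeq(\nabla(w^{n+1})^\sharp,\nabla z)\simeq\langle Jw^{n+1}\circ Y,\psi\rangle .$$
Here the mean of $(w^{n+1})^\sharp$ is $O(b_n)$. By Lemma 4(iii), (18) and (15),
$$\mathcal F(J\varphi^n)\simeq-\langle Ae_\theta,\partial_\theta(z\circ Y)\rangle\simeq-\langle\mathcal Ae,\psi\rangle .$$
In the last step, the term containing $\mathcal K$ is $O(\|e\|\|\psi\|)$ after an integration by parts. Hence
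$$\rho(d_tw^n,\varphi^n)\simeq-\langle Jw^{n+1}\circ Y,\psi\rangle-\langle\mathcal Ae,\psi\rangle.\tag{25}$$

*Third term.* It vanishes for $n=0$. For $n\ge1$, the trace theorem gives $\|(\nabla G\omega^n)\circ Y(t)\|\lesssim\|\omega^n\|_{-s}$ for every $t$, since $s<1/2$. By (19) and Lemma 4(ii), the term is
$$O\big(\|\omega^n\|_{-s}\|\psi\|+E^{1/2}\|w^n\|_1\|\psi\|_*\big)\simeq0.$$

The velocity traces in (24) and (25) cancel, so (23) is $\simeq-\langle\mathcal Ae,\psi\rangle$. Replacing $\psi$ by $Q\psi$ gives $\langle d_t\xi,\psi\rangle\simeq-\langle Q\mathcal Ae,\psi\rangle$.

Since $|\chi_0(k/L)-\chi_0(l/L)|\,|l|\lesssim|k-l|$ and $A$ is smooth, we have $\|(Q\mathcal A-\mathcal AQ)e\|\lesssim\|e\|$. The second bound in (20) lets us replace $\mathcal AQe$ by $\mathcal A\xi$. Thus $\langle d_t\xi+P\mathcal A\xi,\psi\rangle\simeq0$.

By the Hahn–Banach theorem, a linear functional bounded by (22) is a sum of three functionals, each bounded by one of the three terms. ∎

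## 7. Proof of the theorem

### 7.1 The velocity error in a weak norm

Let $\zeta=(1-\Delta)^{-1-s}\bar\omega^{n+1}$. Then
$$\|\zeta\|_{2+s}=\|\bar\omega^{n+1}\|_{-s},\qquad\|\zeta\|_{1+s}=\|\bar\omega^{n+1}\|_{-1-s}.$$
Cauchy–Schwarz in Fourier space gives
$$\|\zeta\|_{C^1}\lesssim\|\zeta\|_{2+s},\qquad\|\zeta\|_{C^{j+1}}\lesssim h^{-(j-s)/2}\|\zeta\|_{2+s}\quad(j\ge1).$$
By (4), Lemma 4(iii) applies to the $0$-field $\zeta$ with $N\lesssim\|\zeta\|_{2+s}$.

Put $f=A\,\partial_\theta(\zeta\circ Y)$. The trace theorem gives $\|f\|_{1/2+s}\lesssim\|\zeta\|_{2+s}$. For a fixed integer $j\ge1/(2\varepsilon)$,
$$\|(1-Q)f\|\lesssim L^{-j}\|\zeta\|_{C^{j+1}}\lesssim h^{1/2}\|\zeta\|_{2+s}.$$
Write $\langle e_\theta,f\rangle=\langle\partial_\theta Qe,f\rangle+\langle e_\theta,(1-Q)f\rangle$. It follows that
$$|\mathcal F(J\Pi\zeta)|\lesssim(\|Qe\|_{1/2-s}+E)\,\|\zeta\|_{2+s}.\tag{26}$$
By (20) and (21), $\|Qe\|_{1/2-s}\lesssim\|\xi\|_{1/2-s}+\|\bar\omega\|_{-1-s}+E$.

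Test (6) with $\Pi\zeta$. The symbol of $-\Delta_h$ is at least $c|k|^2$ for $|k|\le h^{-1/2}$. Lemmas 1 and 2, (26) and Young's inequality therefore give
$$
\begin{aligned}
d_t\|\bar\omega^n\|_{-1-s}^2+c\|\bar\omega^{n+1}\|_{-s}^2\lesssim{}&\|\xi^n\|_{1/2-s}^2+\|\bar\omega^n\|_{-1-s}^2+\|\bar\omega^{n+1}\|_{-1-s}^2\\
&+b_n\|\bar\omega^{n+1}\|_{-1-s}+E_n^2+E_nq_n^2 .
\end{aligned}\tag{27}
$$
Next apply (16) with $\alpha=-s$ to the equation of Proposition 7. Using $\tau\|f_i\|_{-s}^2\lesssim\tau L\|f_i\|_{-1/2-s}^2$ for $i=1,2$, we obtain
$$d_t\|\xi^n\|_{-s}^2+c\|\xi^n\|_{1/2-s}^2\lesssim\|\xi^n\|_{-s}^2+b_n\|\xi^n\|_{-s}+\tau b_n^2+E_n^2+E_nq_n^2.\tag{28}$$

Add $c_1$ times (27) to (28), with $c_1>0$ small enough to absorb $\|\xi^n\|_{1/2-s}^2$. For $y_n=\|\xi^n\|_{-s}^2+c_1\|\bar\omega^n\|_{-1-s}^2$ this gives
$$d_ty_n+c\|\bar\omega^{n+1}\|_{-s}^2\lesssim y_n+y_{n+1}+b_n(y_n+y_{n+1})^{1/2}+\tau b_n^2+E_n^2+E_nq_n^2 .$$
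Initially $\|\xi^0\|+\|\bar\omega^0\|\lesssim h$. Sum in time, absorb the terms containing $b_n$ by Young's inequality, and apply the discrete Gronwall lemma. With Proposition 5, the result is
$$y_m+\sum_{n<m}\tau b_n^2\lesssim h^2+\sum_{n<m}\tau(E_n^2+E_nq_n^2)\lesssim\gamma E_m^2.\tag{29}$$
The Gronwall constant depends on $T$ but not on $K$ or $\lambda$.

### 7.2 Closing the induction

Duhamel's formula, (17) and Proposition 7 give
$$\|\xi^m\|\lesssim h+\sum_{n<m}\tau\Big(b_n+(t_m-t_n)^{-1/3}E_n^{1/2}q_n+(t_m-t_n)^{-1/2-s}E_n\Big).$$
By Cauchy–Schwarz, (29) and Proposition 5, the first two sums are $O(\gamma^{1/2}E_m)$. The third is at most
$$E_m\int_0^\infty t^{-1/2-s}\exp(-\lambda t)\,dt\lesssim\lambda^{s-1/2}E_m .$$
By (20), (21) and (29), $\|\xi^m-Qe^m\|\lesssim\gamma^{1/2}E_m$. By Proposition 5,
$$\|(1-Q)e^m\|\lesssim L^{-1}\|e^m_\theta\|\lesssim\gamma^{1/2}E_m.$$
Altogether,
$$\|e^m\|\le C(\gamma^{1/2}+\lambda^{s-1/2})E_m,\qquad\|e_\theta^m\|^2+\|w^m\|^2\le C\gamma E_m,$$
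with $C$ independent of $K$, $\lambda$ and $m$.

Choose $K$ and $\lambda$ so large that (H$_0$) holds and both prefactors are at most $1$. Then choose $c_0$ and $h_0$ as required above. This proves (H$_m$) and completes the induction.

Now $E_n\le Ch$ for all $t_n\le T$, which gives both position estimates. On the grid, $\|v_h-v\|_\infty\lesssim h$ and $\|\nabla_h(v_h-v)\|\lesssim h^{1/2}$, as in the proof of Lemma 2. So Proposition 5 gives the energy estimate of the theorem.

Finally, (3), Lemma 1 and (21) give
$$\|w^n\|\lesssim h^{-s/2}\|\bar\omega^n\|_{-s}+h^{1/2}\|w^n\|_1 .$$
By (29) and Proposition 5, $\sum_n\tau\|w^n\|^2\le Ch^{2-s}$. Since $s=4\varepsilon$, this is the velocity estimate.

### 7.3 The Stokes case

Let $\rho=0$. Set $w^0=0$, and delete $\|w^n\|^2$ from (H$_n$) and $\|w^m\|^2$ from Proposition 5. All terms containing $B$ or $d_tw$ disappear. Lemma 4(ii), (20) and the second bound in (21) are not needed.

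In the proof of Proposition 5, Poincaré's inequality gives $\|w^{n+1}\|\lesssim\mathcal D$, because $w^{n+1}$ has mean zero. The rest of that proof is unchanged.

In §6 we have $\xi^n=Qe^n$ and $f_0^n=0$. So (28) holds without the terms containing $b_n$, and it yields
$$\sum_{n<m}\tau\|Qe^n\|_{1/2-s}^2\lesssim\gamma E_m^2.$$
Testing (6) with $\Pi\zeta$ and using (26) gives $\|\bar\omega^{n+1}\|_{-s}\lesssim\|Qe^n\|_{1/2-s}+E_n$, again because the mean vanishes. Hence $\sum_{n<m}\tau b_n^2\lesssim\gamma E_m^2$, and §7.2 applies. ∎
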